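\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bX}{{\mathbb X}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Stable rates of mixing]{Stable rates of mixing for non-hyperbolic automorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

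\begin{abstract}
Consider an irreducible ergodic automorphism of the torus with two dimensional centre, for example any ergodic automorphism of $\bT^4$ that is not Anosov. We prove that every smooth volume preserving diffeomorphism close to it mixes H\"older observables at least at a stretched exponential rate. The rate is exponential whenever the stable and unstable directions are not jointly integrable, and it is exponential for all symplectic perturbations. No genericity is required and nothing is assumed on the central Lyapunov exponents. The proof rests on two estimates for the transfer operator, both valid for a centre of any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The correlations of an Anosov diffeomorphism are governed by the discrete spectrum of its transfer operator. A central direction destroys the compactness behind this fact, since an oscillation along the centre need not change frequency under the dynamics. Butterley, Kiamari and Liverani meet this obstacle in \cite[Section 5.1]{BKL}. They locate the spectrum of hyperbolic toral automorphisms by commuting the transfer operator with unstable derivatives. They leave open the case of ergodic automorphisms with a centre and, more generally, that of partially hyperbolic maps. They also point out that for nonlinear maps the unstable vector fields are too rough to be used as derivatives.

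A linear ergodic automorphism can be treated with Fourier series, and it is exponentially mixing \cite{Katz,Lind}. The difficulty lies in its perturbations. The linear map is not accessible, its central exponents vanish, and it mixes for an arithmetic reason which has no evident nonlinear counterpart. Even the persistence of ergodicity, a question raised in \cite{HPS}, was established only much later by Rodriguez Hertz \cite{RH}, for irreducible automorphisms with two dimensional centre. Avila and Viana \cite{AV} then proved that on $\bT^4$ the symplectic perturbations are Bernoulli. These theorems are qualitative, as is the ergodicity theorem for accessible systems of Burns and Wilkinson \cite{BW}.

Rates of mixing in the presence of a centre have been obtained under further hypotheses. Examples are a mostly contracting centre \cite{D00}, compact group extensions \cite{D02}, three dimensional Anosov flows \cite{TZ}, and endomorphisms with a transversality or expansion property \cite{CL,Ts}. None of these hypotheses holds on a whole neighbourhood of a non-hyperbolic automorphism, and we are not aware of any rate valid on such a neighbourhood.

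Here we obtain one for the automorphisms of \cite{RH} that have a centre. We keep from \cite{BKL} the idea of pairing the transfer operator with an operator acting along the invariant foliations. Instead of derivatives we use local averages $Q_u,Q_s$ along unstable and stable leaves, which make sense for rough foliations. The paper is arranged as follows.

In section \ref{sec:setting} we state the main result, Theorem \ref{thm:main}, and construct the averaging operators.

In section \ref{sec:acc} we consider accessible maps. We prove exponential mixing unless the holonomies preserve a family of probability measures on the central codirections. In the absence of such a family, no long orbit of a covector can be typical both along unstable and along stable leaves. This implies that the transfer operator, placed between $Q_u$ and $Q_s$, suppresses high frequencies.

In section \ref{sec:int} we consider the opposite situation, in which the two strong foliations are jointly integrable. Here we recover the arithmetic of the linear map and obtain a stretched exponential rate.

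In section \ref{sec:two} we show that, when the centre is two dimensional, these two cases cover all perturbations. We do not reach an exponential rate for the integrable perturbations that are not symplectic. This is discussed in section \ref{sec:concl}.

\section{Perturbations of toral automorphisms}\label{sec:setting}
Throughout, $A\in SL(d,\bZ)$ is ergodic, that is, no eigenvalue is a root of unity. We write $\bR^d=E^u\oplus E^c\oplus E^s$ and $x=x^u+x^c+x^s$. We suppose that $E^c\neq\{0\}$ and that $B=A|_{E^c}$ is diagonalizable over $\bC$. We use a Euclidean norm for which the splitting is orthogonal, $B$ is an isometry, and $A|_{E^s}$, $A^{-1}|_{E^u}$ are contractions.

Let $f$ be a $\mathcal C^\infty$ diffeomorphism of $\bT^d$ that preserves the Lebesgue measure $m$ and is $\mathcal C^1$ close to $A$. Let $F$ be a lift of $f$. The transfer operator and the correlation function are
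\[
\cL\vf=\vf\circ f^{-1},\qquad \mathrm{Cor}_n(\vf,\psi)=\int \vf\cdot\psi\circ f^n\,dm-\int\vf\,dm\int\psi\,dm .
\]
The map is \emph{accessible} if any two points of the torus are joined by a path made of finitely many stable and unstable arcs.

\begin{thm}\label{thm:main}
Suppose that the characteristic polynomial of $A$ is irreducible over $\mathbb Q$ and that $\dim E^c=2$. Then $A$ has a $\mathcal C^{22}$ neighbourhood $\cU$ with the following property. For every volume preserving $\mathcal C^\infty$ diffeomorphism $f\in\cU$ and every $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
|\mathrm{Cor}_n(\vf,\psi)|\le C e^{-cn^{\gamma}}\|\vf\|_{\mathcal C^\alpha}\|\psi\|_{\mathcal C^\alpha}\qquad (n\ge0)
\]
with $\gamma=1/4$. The estimate holds with $\gamma=1$ in each of the following cases:
\begin{enumerate}[(i)]
\item the stable and unstable directions of $f$ are not jointly integrable;
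\item $f$ preserves a constant symplectic form.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:clt}
For every such $f$, all real H\"older observables satisfy the central limit theorem, possibly with zero variance.
\end{cor}

\begin{rem}
An ergodic automorphism of $\bT^4$ is either Anosov or satisfies the hypotheses of Theorem \ref{thm:main}. Thus every ergodic symplectic automorphism of $\bT^4$ is stably exponentially mixing among smooth symplectic maps. The $\mathcal C^{22}$ topology enters only through the result of \cite{RH} quoted as Theorem \ref{thm:RH}.
\end{rem}

The proofs are completed in section \ref{sec:two}.

\subsection{The foliations}
The numbers $\lambda>1$ and $\theta\in(0,1)$ depend only on $A$, and $\theta$ will be decreased finitely many times. The number $\ve>0$ is small in terms of these, and it fixes the size of the $\mathcal C^1$ neighbourhood. The letters $C,c$ denote positive constants that may depend on $f$ and change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. Functions and measures on $\bT^d$ are identified with periodic ones on $\bR^d$, and leaves are always taken in $\bR^d$.

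We use the following standard facts, see \cite{HPS,PSW,PS,RH}.
\begin{enumerate}[(G1)]
\item There is a $\theta$-H\"older invariant splitting $E^u_f\oplus E^c_f\oplus E^s_f$ with $\|Df|_{E^s_f}\|\le\lambda^{-1}$, $\|Df^{-1}|_{E^u_f}\|\le\lambda^{-1}$ and
\[
M_n:=\max_{|j|\le n}\|Df^j|_{E^c_f}\|_\infty\le Ce^{\ve n}.
\]
There are $\theta$-H\"older invariant foliations $W^u,W^s,W^c,W^{cu},W^{cs}$. Their leaves are graphs of small slope over the corresponding linear spaces.
\item The leaves of $W^{cu}$ are $\mathcal C^3$, and inside each of them $W^u$ is a $\mathcal C^2$ foliation. The bounds are uniform, and the derivative of the holonomy depends continuously on the leaf. The same holds for $W^s$ inside $W^{cs}$.
\item The limits $\pi^u x=\lim A^{-n}(F^nx)^u$ and $\pi^sx=\lim A^n(F^{-n}x)^s$ define a H\"older map $\pi=\pi^u+\pi^s$. It satisfies $\pi F=A\pi$ and $\pi(x+e)=\pi x+e^u+e^s$ for $e\in\bZ^d$. The level sets of $\pi^s,\pi^u,\pi$ are the leaves of $W^{cu},W^{cs},W^c$. The map $\pi^u$ is a homeomorphism from each unstable leaf onto $E^u$, and similarly for $\pi^s$.
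\item The foliations $W^u,W^s$ are absolutely continuous with H\"older Jacobians. The conditional measures of $m$ on an unstable leaf $W$ are proportional to the measure $m_W$ whose density $\rho$ with respect to the leaf volume satisfies
\[
\frac{\rho(y)}{\rho(x)}=\prod_{j\ge1}\frac{|\det Df|_{E^u_f}(F^{-j}x)|}{|\det Df|_{E^u_f}(F^{-j}y)|}.
\]
This ratio grows at most polynomially in $|x-y|$, and $F_*m_W$ is proportional to $m_{FW}$. The same holds for stable leaves, with $f^{-1}$ in place of $f$.
\end{enumerate}

For $a\in E^u$ let $U_ax$ be the point of $W^u(x)$ with $\pi U_ax=\pi x+a$. For $b\in E^s$ define $S_bx\in W^s(x)$ in the same way. These are actions of $E^u$ and $E^s$ on $\bR^d$. They are locally $\theta$-H\"older, commute with integer translations, and map centre leaves diffeomorphically onto centre leaves. Moreover $|U_ax-x|\le C(1+|a|)$ and $|S_bx-x|\le C(1+|b|)$.

The foliation $W^{cu}$ need not be absolutely continuous, so we approximate it. Let $\cF_n$ be the image under $F^n$ of the foliation by translates of $E^u\oplus E^c$.

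\begin{lem}\label{lem:fake}
Let $\Sigma,\Sigma'$ be two stable leaves, or two translates of $E^s$. Let $y\mapsto y'$ be the holonomy of $\cF_n$ from $\Sigma$ to $\Sigma'$, and let $J$ be its Jacobian. If $|y-y'|\le r\le1$, then
\[
\max_{0\le j\le n}|F^{-j}y-F^{-j}y'|\le CM_nr,\qquad |\log J(y)|\le C(n+1)(M_nr)^\theta,
\]
and $\dist(y',W^{cu}(y))\le CM_n\lambda^{-n}$.
\end{lem}
\begin{proof}
A vector tangent to $\cF_n$ stays in a narrow cone around $E^u\oplus E^c$ for $n$ backward iterates. Its length is therefore comparable to that of its component in $E^u_f\oplus E^c_f$, which grows at most by a factor $CM_n$. This gives the first bound. The same bound holds on the leaves of $W^{cu}$.

The plane fields $DF^{-j}E^s$ have Lipschitz constant at most $Ce^{Cj}$ and converge exponentially to $E^s_f$, with rates depending only on $A$. Hence they are uniformly $\theta$-H\"older. In both cases, then, the tangent planes to $F^{-j}\Sigma$ and $F^{-j}\Sigma'$ at $F^{-j}y$ and $F^{-j}y'$ differ by at most $C(M_nr)^\theta$. Write the holonomy as $F^{-n}$, followed by the projection along $E^u\oplus E^c$, followed by $F^n$. The chain rule gives the second bound.

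Finally let $y''=W^s(y')\cap W^{cu}(y)$. Both $F^{-n}y'$ and $F^{-n}y''$ are within $CM_n$ of $F^{-n}y$. They lie on one stable leaf, so $|y'-y''|\le CM_n\lambda^{-n}$.
\end{proof}

\subsection{The averaging operators}
Fix $\chi_0\in\mathcal C_c^\infty(\bR^d)$, nonnegative and equal to $1$ on the ball of radius $2$. On an unstable leaf $W$, with volume $dz$, put $\chi_z(x)=\chi_0(x-z)/\int_W\chi_0(x-z')\,dz'$ and
\[
Q_uh(x)=\int_W\chi_z(x)\,\frac{m_W(\chi_zh)}{m_W(\chi_z)}\,dz=:\int_{W}q(x,y)h(y)\,dy .
\]
This is a Markov operator, symmetric and nonnegative on $L^2(m_W)$. Hence it is self-adjoint on $L^2(m)$, with $0\le Q_u\le1$. The kernel $q$ is $\theta$-H\"older, vanishes for $|x-y|\ge C$, and is bounded below for $|x-y|\le1$. We define $Q_s$ in the same way on stable leaves. Note that
\begin{equation}\label{eq:flat}
\|(1-Q_u)\cL^n\vf\|_\infty+\|(1-Q_s)\cL^{-n}\vf\|_\infty\le C\lambda^{-n}\|\vf\|_{\mathcal C^1}.
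\end{equation}
Note also that $Q_sh$ is $\theta$-H\"older along stable leaves, with constant $C\|h\|_\infty$.

\begin{lem}\label{lem:Q}
For all $n\ge0$,
\begin{align}
\|Q_s\cL^n\vf\|_{\mathcal C^\theta}&\le C(n+1)M_n\|\vf\|_{\mathcal C^1},\label{eq:holder}\\
\|Q_s\cL^n(1-Q_s)h\|_\infty&\le C\lambda^{-\theta n}\|h\|_\infty.\label{eq:absorb}
\end{align}
The same holds with $Q_u,\cL^{-1}$ in place of $Q_s,\cL$.
\end{lem}
\begin{proof}
Let $|x-x'|=r$. On the support of $q(x,\cdot)$, the holonomy of $\cF_n$ from $W^s(x)$ to $W^s(x')$ moves points by at most $Cr^\theta$. Use it to change variables in the integral defining $Q_s\cL^n\vf(x')$. By Lemma \ref{lem:fake}, the changes in the kernel, in the volume element and in $\vf\circ F^{-n}$ give a total error of at most $C(n+1)M_nr^{\theta^2}\|\vf\|_{\mathcal C^1}$. This is \eqref{eq:holder}, after decreasing $\theta$.

Next, $Q_s\cL^ng(x)=\int\kappa g\,dm_W$, where $W=F^{-n}W^s(x)$, $\kappa=(q(x,\cdot)/\rho)\circ F^n$, and $m_W$ is the pullback of $m_{W^s(x)}$ normalized by $\rho(x)=1$. By symmetry, $\int\kappa\,(1-Q_s)h\,dm_W=\int h\,(1-Q_s)\kappa\,dm_W$. The function $(1-Q_s)\kappa$ is $O(\lambda^{-\theta n})$ and its support has bounded $m_W$ measure. This gives \eqref{eq:absorb}.
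\end{proof}

\section{Accessible maps}\label{sec:acc}
Let $\hat f$ be the smooth map induced by $f$ on the bundle $S^*\bT^d$ of unit covectors. Let $\bX\subset S^*\bT^d$ be the compact invariant set of covectors vanishing on $E^u_f\oplus E^s_f$. Its fibre $\bX_x$ is the sphere of the dual of $E^c_f(x)$. If $y=U_ax$ or $y=S_bx$, the derivative of $U_a$ or $S_b$ along the centre induces a \emph{holonomy} $H_{x,y}:\bX_x\to\bX_y$. The holonomies commute with $\hat f$.

\begin{thm}\label{thm:acc}
Let $f$ be accessible. Suppose that there is no continuous family $(\mu_x)$ of probability measures on the fibres $\bX_x$ that is invariant under $\hat f$ and under the stable and unstable holonomies. Then
\[
|\mathrm{Cor}_n(\vf,\psi)|\le Ce^{-cn}\|\vf\|_{\mathcal C^1}\|\psi\|_{\mathcal C^1}.
\]
\end{thm}

We assume these hypotheses for the rest of the section. Since $\ve$ is small, $f$ is centre bunched. We need three known results on accessible, centre bunched, volume preserving $\mathcal C^2$ maps.
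\begin{itemize}
\item The map is mixing \cite{BW}.
\item Any two points are joined by a path with a uniformly bounded number of stable and unstable arcs of bounded length \cite[Section 4]{W}.
\item Suppose that a measurable family $(\mu_x)$ is invariant under stable holonomy on a set of full measure, and under unstable holonomy on a set of full measure. Then it agrees almost everywhere with a continuous family invariant under both \cite[Theorem D]{ASV}.
\end{itemize}

\subsection{Stationary measures}
The averaging operators lift to Markov operators on $\mathcal C^0(\bX)$. For $\hat x\in\bX_x$ we set $\hat Q_ug(\hat x)=\int q(x,y)g(H_{x,y}\hat x)\,dy$, and similarly for $\hat Q_s$.

\begin{lem}\label{lem:nomeasure}
No probability measure on $\bX$ is invariant under all of $\hat f$, $\hat Q_u$ and $\hat Q_s$.
\end{lem}
\begin{proof}
Suppose that $\hat\nu$ is such a measure and let $\nu$ be its projection to $\bT^d$. We first show that $\nu=m$. We use thin boxes modelled on the juliennes of Pugh and Shub, see \cite{BW}. For $n$ large and $r\asymp e^{-2\ve n}$ let
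\[
P(x,r)=\{y:\ |A^n(\pi^uy-\pi^ux)|\le1,\ |A^{-n}(\pi^sy-\pi^sx)|\le1,\ |y-x|\le r\}.
\]
Let $J^u(x)=|\det DF^n|_{E^u_f(x)}|$, $J^s(x)=|\det DF^{-n}|_{E^s_f(x)}|$ and $J=J^uJ^s$.

A point $y\in P(x,r)$ is joined to some $y_1\in W^c(x)$ by a stable and an unstable arc of length at most $C\lambda^{-n}$. Therefore
\[
|F^jy-F^jx|\le C(\lambda^{|j|-n}+e^{\ve |j|}r)\qquad(|j|\le n).
\]
It follows that $J^u(y)\asymp J^u(x)$ and $J^s(y)\asymp J^s(x)$. The first inequality defining $P(x,r)$ cuts out a cell of $W^u(y)$. The image of this cell under $F^n$ has bounded diameter and contains a ball of fixed radius. So the cell has diameter at most $C\lambda^{-n}$ and volume $\asymp J^u(x)^{-1}$.

Let $x'=U_ax$ with $|a|\le1$. Then $|U_ay_1-x'|\le Cr$, and $\lambda^{-\theta n}\ll r$. Hence every unstable leaf meeting $P(x,r)$ meets $P(x',Cr)$ in a full cell. Let $\Sigma$ be the set of points of these leaves within a large fixed distance of $x$. The identity $\nu=\nu Q_u$ gives $\nu(P(x,r))\le C\nu(\Sigma)/J^u(x)$. The identity $\nu=\nu Q_u^p$, with $p$ large and fixed, gives $\nu(P(x',Cr))\ge c\,\nu(\Sigma)/J^u(x')$. Since $J^s(x)\asymp J^s(x')$, we obtain
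\begin{equation}\label{eq:harnack}
J(x)\,\nu(P(x,r))\le CJ(x')\,\nu(P(x',Cr)).
\end{equation}
The same argument applies to $x'=S_bx$. By accessibility, \eqref{eq:harnack} holds for all $x,x'$, with a larger $C$.

Each box is covered by a bounded number of boxes with centres on the same centre leaf and radius smaller by any fixed factor. Combining this with \eqref{eq:harnack}, we find a number $d_\nu$, depending on $n$, such that $J(x)\nu(P(x,r))\asymp d_\nu$ for all $x$. The same reasoning gives $J(x)m(P(x,r))\asymp d_m$. The relation $y\in P(x,r)$ is symmetric. So for continuous $g>0$ and $n$ large,
\[
d_m\int g\,d\nu\asymp\int g(y)J(y)m(P(y,r))\,d\nu\asymp\int g(x)J(x)\nu(P(x,r))\,dm\asymp d_\nu\int g\,dm ,
\]
with constants independent of $g$. Taking $g=1$ gives $d_m\asymp d_\nu$. Thus $\nu\le Cm$, and $\nu=m$ by ergodicity.

Now write $\hat\nu=\int\mu_x\,dm(x)$ and $Q^{(k)}=\cL^kQ_u\cL^{-k}$. The measure $\hat\nu$ is invariant under the lift of $Q^{(k)}$, and $Q^{(k)}$ is self-adjoint. So for almost every $x$ and all $k$,
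\[
\mu_x=\int (H_{y,x})_*\mu_y\ Q^{(k)}(x,dy).
\]
If $x'\in W^u(x)$, then $Q^{(k)}(x,\cdot)-Q^{(k)}(x',\cdot)\to0$ in total variation as $k\to\infty$. Hence $(\mu_x)$ is invariant under unstable holonomy on a set of full measure. The same holds for stable holonomy. The family therefore has a continuous version, invariant under the holonomies and under $\hat f$. This contradicts the hypothesis.
\end{proof}

\subsection{Large deviations}
Consider the linear space of functions
\[
(g_0\circ\hat f-g_0)+(g_1-\hat Q_ug_1)+(g_2-\hat Q_sg_2),\qquad g_0,g_1,g_2\ \text{real and Lipschitz on }\bX.
\]
If it contained no strictly positive function, the Hahn--Banach theorem would give a probability measure annihilating it, contrary to Lemma \ref{lem:nomeasure}. So we can choose the $g_i$ such that $w_u=g_1-\hat Q_ug_1$ and $w_s=g_2-\hat Q_sg_2$ satisfy
\begin{equation}\label{eq:HB}
\sum_{j=0}^{n-1}(w_u+w_s)\circ\hat f^j\ge n-C\qquad\text{on }\bX.
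\end{equation}
Along every orbit, one of the two Birkhoff sums is therefore large. The next lemma says that the sum of $w_u$ is rarely large on an unstable leaf. Estimates of this kind go back to \cite{D04}.

\begin{lem}\label{lem:LD}
For each $\rho_0>0$ there are $C,c>0$ such that, for all $x$, all $\hat x\in\bX_x$ and all $n$, the set
\[
\Big\{y\in W^u(x):\ |y-x|\le\rho_0,\ \sum_{j=0}^{n-1}w_u(\hat f^jH_{x,y}\hat x)\ge n/10\Big\}
\]
has leaf volume at most $Ce^{-cn}$. The same holds for $w_s$, $\hat f^{-1}$ and stable leaves.
\end{lem}
\begin{proof}
Let $W=W^u(x)$ and normalize $m_W$ by $\rho(x)=1$. Through the holonomies and $\hat f$, the point $\hat x$ determines a lift to $\bX$ of each leaf $F^nW$. We regard $g_1$ and $w_u$ as functions on these leaves, where they are uniformly H\"older. For $t\in(0,1)$ and $y\in F^nW$ put
\[
\kappa_n(y)=\exp\Big(-|F^{-n}y-x|+t\sum_{j=1}^nw_u(F^{-j}y)\Big),\qquad I_n=\int\kappa_n\,dF^n_*m_W .
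\]
We have $I_0\le C$. On sets of bounded diameter, $\log\kappa_n$ oscillates by at most $C(\lambda^{-n}+t)$. Hence $|(1-Q_u)\kappa_n|\le C(\lambda^{-n}+t)\kappa_n$. By the symmetry of $Q_u$,
\[
\begin{split}
I_{n+1}=\int\kappa_ne^{tw_u}\,dF^n_*m_W&\le(1+Ct^2)I_n+t\int g_1\,(1-Q_u)\kappa_n\,dF^n_*m_W\\
&\le(1+Ct^2+Ct\lambda^{-n})I_n.
\end{split}
\]
Thus $I_n\le Ce^{Ct^2n}$. Markov's inequality with $t$ small concludes the proof.
\end{proof}

\subsection{High frequencies}
We now turn \eqref{eq:HB} and Lemma \ref{lem:LD} into an operator estimate. Fix $\omega\in\mathcal C_c^\infty((\frac12,2))$, real, with $\sum_{i\in\bZ}\omega(2^{-i}\,\cdot)=1$. Let $\Pi_\Lambda$ be the Fourier multiplier $\omega(|\xi|/\Lambda)$. Operator norms are taken on $L^2(m)$.

\begin{prop}\label{prop:high}
There is $C_*$ such that, for $k$ large and $\Lambda\ge e^{C_*k}$,
\[
\|Q_s\cL^k\,\Pi_\Lambda\,\cL^kQ_u\|\le Ce^{-ck}.
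\]
\end{prop}

We begin by splitting $\Pi_\Lambda$. Extend $w_u,w_s$ continuously to $S^*\bT^d$, and write $\Sigma w=\sum_{j=-k}^{k-1}w\circ\hat f^j$. Let $|\xi|_u$ and $|\xi|_s$ be the norms of the restrictions of a covector to $E^u_f$ and $E^s_f$. For a large constant $C_1$ put $\delta=e^{-C_1k}$ and define subsets of $S^*\bT^d$ by
\[
\begin{aligned}
\Omega_1&=\{|\xi|_u\ge\delta\}, &\qquad \Omega_2&=\{|\xi|_u,|\xi|_s\le\delta,\ \Sigma w_u\ge k/2\},\\
\Omega_3&=\{|\xi|_s\ge\delta\}, & \Omega_4&=\{|\xi|_u,|\xi|_s\le\delta,\ \Sigma w_s\ge k/2\}.
\end{aligned}
\]
A point outside $\Omega_1\cup\Omega_3$ is within $C\delta$ of $\bX$. Its orbit is then uniformly close to an orbit in $\bX$ for $|j|\le k$. By \eqref{eq:HB}, the four sets cover $S^*\bT^d$ when $k$ is large.

Take a smooth partition of unity $\beta_1,\dots,\beta_4$ subordinate to the $e^{-C_2k}$-neighbourhoods of these sets, with $\|\beta_l\|_{\mathcal C^p}\le C_pe^{pC_2k}$. If $C_2$ is large, the inequalities defining $\Omega_l$ hold on the support of $\beta_l$, after changing $\delta$ by a factor $2$ and replacing $k/2$ by $k/3$. Put
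\[
b_l(x,\xi)=\beta_l\Big(x,\frac{\xi}{|\xi|}\Big)\,\omega\Big(\frac{|\xi|}\Lambda\Big),\qquad \Op(b)h(x)=\sum_{\xi\in2\pi\bZ^d}b(x,\xi)\hat h(\xi)e^{i\xi\cdot x}.
\]
Also put
\[
Z=\Lambda^{\theta/(2d+8)},\qquad T=Z/\Lambda .
\]
The constant $C_*$ is chosen after $C_1$ and $C_2$. We take it so large that each of the finitely many factors $e^{Ck}$ below is at most $Z^{1/10}$. The symbols $b_l$ then form a bounded subset of the class $S^0_{3/4,1/4}$. The standard calculus \cite{Taylor} gives
\begin{equation}\label{eq:calculus}
\|\Op(b_l)\|\le C,\qquad\|\Op(b_l)-\Op(b_l)^*\|\le C\Lambda^{-1/2}.
\end{equation}

We need two auxiliary lemmata. The first describes the frequencies of $\Op(b_l)h$ on a small piece of a submanifold. Its proof is a Taylor expansion and is given in Appendix \ref{app}. Let $\cM h$ be the convolution of $|h|$ with $\Lambda^d(1+\Lambda|\cdot|)^{-d-1}$, so that $\|\cM h\|_2\le C\|h\|_2$. For $p\le d$, let $G\ge0$ be a smooth function on $\bR^p$, supported in the unit ball and equal to $1$ near $0$.

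\begin{lem}\label{lem:local}
Let $Y$ be a map from the unit ball of $\bR^p$ to $\bR^d$, with first and second derivatives bounded by $e^{Ck}$. Let $L=DY(0)$ and $\|\tilde q\|_{\mathcal C^\theta}\le C$. Then
\[
G(t/T)\,\tilde q(t)\,(\Op(b_l)h)(Y(t))=v(t)+e(t),
\]
where the Fourier transform of $v$ is supported within distance $\Lambda Z^{-1/2}$ of the set $\{L^{\mathsf T}\xi: b_l(Y(0),\xi)\ne0\}$, and
\[
|e(t)|\le Z^{-1}(1+|t|/T)^{-d-1}\cM h(Y(0)).
\]
\end{lem}

The second lemma replaces Fubini's theorem along $W^{cu}$. For $t\in E^c$, let $x_t$ be the point of $W^{cu}(x)$ such that $x_t-x-t\in E^s$.

\begin{lem}\label{lem:fubini}
Let $\Lambda$ be large, $|t|\le\Lambda^{-1/2}$ and $g\ge0$. Each of the two integrals $\int g\,dm$ and $\int g(x_t)\,dm(x)$ is at most $C$ times the other, plus $\Lambda^{-d-4}\|g\|_{\mathcal C^\theta}$.
\end{lem}
\begin{proof}
Define $x_t^{(n)}$ like $x_t$, using $\cF_n$ instead of $W^{cu}$. By Lemma \ref{lem:fake}, $|x_t^{(n)}-x_t|\le CM_n\lambda^{-n}$. Take $n=\lceil K\log\Lambda\rceil$, with $K$ depending only on $A$, so that the $\theta$-th power of this distance is $o(\Lambda^{-d-4})$. The map $x\mapsto x_t^{(n)}$ is a diffeomorphism of the torus. Its Jacobian is that of the holonomy of $\cF_n$ between two translates of $E^s$. Since $\ve$ is small, $M_n|t|\le\Lambda^{-1/4}$. Lemma \ref{lem:fake} then bounds this Jacobian above and below.
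\end{proof}

\begin{proof}[{\bfseries Proof of Proposition \ref{prop:high}}]
By \eqref{eq:calculus},
\[
\Pi_\Lambda=\Op(b_1)^*+\Op(b_2)^*+\Op(b_3)+\Op(b_4)+O(\Lambda^{-1/2}).
\]
It suffices to bound $Q_u\cL^{-k}\Op(b_l)$ for $l=1,2$, and $Q_s\cL^k\Op(b_l)$ for $l=3,4$. Time reversal exchanges the two problems, so we treat the first.

Let $\|h\|_2=1$ and $\chi=\Op(b_l)h$. For $a\in E^u$, let $y(x,a)$ be the point of $W^u(x)$ whose component in $E^u$ is $x^u+a$. Then
\[
V(x):=Q_u\cL^{-k}\chi(x)=\int_{|a|\le C}\tilde q(x,a)\,\chi(F^ky(x,a))\,da ,
\]
with $\tilde q$ H\"older and compactly supported in $a$. A fixed power of $Q_u$ has a kernel bounded below on any given bounded range. Therefore
\begin{equation}\label{eq:leafL2}
\int\!\!\int_{|a|\le C}|g(F^ky(x,a))|^2\,da\,dm(x)\le C\|g\|_2^2\qquad\text{for all }g.
\end{equation}

\emph{The case $l=1$.} Replace $a$ by $a+t$ and average over $t\in E^u$ with weight $G(t/T)$. Apply Lemma \ref{lem:local} to $Y(t)=F^ky(x,a+t)$. Here $L$ maps $E^u$ onto $E^u_f$ with bounded inverse. On the support of $b_1$ we thus have $|L^{\mathsf T}\xi|\ge c\,\delta\Lambda>\Lambda Z^{-1/2}$, and so $\int v\,dt=0$. Only the error $e$ contributes, and \eqref{eq:leafL2} gives $\|V\|_2\le CZ^{-1}$.

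\emph{The case $l=2$.} Now let $t$ range over $E^c$. Denote by $\|\cdot\|_T$ the $L^2$ norm for the measure $T^{-\dim E^c}dt$. Set
\[
u_{x,a}(t)=G(t/T)\,\tilde q(x_t,a)\,\chi(F^ky(x_t,a)),\qquad\text{so that}\quad \int u_{x,a}(t)\,da=G(t/T)V(x_t).
\]
The functions $|V|^2$ and $x\mapsto\int|\tilde q(x,a)\chi(F^ky(x,a))|^2da$ have $\mathcal C^\theta$ norm at most $\Lambda^{d+3}$. So Lemma \ref{lem:fubini}, \eqref{eq:calculus} and \eqref{eq:leafL2} give
\begin{equation}\label{eq:twofubini}
\|V\|_2^2\le C\int\Big\|\int u_{x,a}\,da\Big\|_T^2dm+\frac C\Lambda,\qquad\int\!\!\int\|u_{x,a}\|_T^2\,da\,dm\le C.
\end{equation}
By (G2), Lemma \ref{lem:local} applies to $Y(t)=F^ky(x_t,a)$. For $|a|\le C$ we obtain $u_{x,a}=v_{x,a}+e_{x,a}$, with $\iint\|e_{x,a}\|_T^2\,da\,dm\le CZ^{-2}$.

We claim that, for each $x$ and each frequency $\tau$,
\begin{equation}\label{eq:rare}
\big|\{a:\ \tau\in\operatorname{supp}\widehat{v_{x,a}}\}\big|\le Ce^{-ck}.
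\end{equation}
Let $\xi_0$ be the covector at $x$ that vanishes on $E^u_f\oplus E^s_f$ and whose pullback by $t\mapsto x_t$ at $t=0$ is $\tau$. Restrict $L^{\mathsf T}$ to the covectors at $Y(0)$ that vanish on $E^u_f\oplus E^s_f$. This restriction is an isomorphism, and it and its inverse have norm at most $e^{Ck}$, with $C$ independent of $C_1$. The preimage $\xi_1$ of $\tau$ is obtained by transporting $\xi_0$ first by the unstable holonomy and then by $F^k$.

Suppose that $\tau\in\operatorname{supp}\widehat{v_{x,a}}$. Then $\xi_1$ is within $e^{Ck}(\delta+Z^{-1/2})\Lambda$ of a covector $\xi$ with $b_2(Y(0),\xi)\neq0$. In particular $\xi_0\ne0$, and we call $\hat x\in\bX_x$ its direction. If $C_1$ is large, the orbits of the directions of $\xi$ and $\xi_1$ are uniformly close for $|j|\le k$. Hence
\[
\sum_{j=0}^{2k-1}w_u(\hat f^jH_{x,y(x,a)}\hat x)\ge k/4 .
\]
The point $\hat x$ does not depend on $a$, so \eqref{eq:rare} follows from Lemma \ref{lem:LD}.

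By Plancherel's theorem, \eqref{eq:rare} and the Cauchy--Schwarz inequality in $a$,
\[
\Big\|\int v_{x,a}\,da\Big\|_T^2\le Ce^{-ck}\int\|v_{x,a}\|_T^2\,da .
\]
With \eqref{eq:twofubini}, this yields $\|V\|_2^2\le C(e^{-ck}+Z^{-2}+\Lambda^{-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:acc}}
For $i\ge0$, let $\Delta_i$ be the projection on the Fourier modes $2\pi e$, $e\in\bZ^d$, with $2^i\le\|e\|_\infty<2^{i+1}$. Proposition \ref{prop:high} implies a gain of regularity that is uniform in time.

\begin{lem}\label{lem:smoothing}
There are $\sigma,K>0$ such that, for all $i,j\ge0$ and $n\ge K(j+1)$,
\[
\|\Delta_iQ_s\cL^n\Delta_j\|\le C2^{-2\sigma i}.
\]
\end{lem}
\begin{proof}
We may assume that $i$ is large. Let $k=\lfloor\eta i\rfloor$, with $\eta>0$ small. We first show that
\begin{equation}\label{eq:sandwich}
\|\Delta_iQ_s\cL^{2k}Q_u\|\le Ce^{-ck}.
\end{equation}
Insert a dyadic decomposition between the two factors $\cL^k$. By \eqref{eq:holder}, the frequencies below $e^{C_*k}$ contribute at most $2^{-\theta i}e^{Ck}$. This is less than $e^{-k}$ if $\eta$ is small. The adjoint $\cL^{-k}Q_s\Delta_i$ maps $L^2$ to $\mathcal C^\theta$ with norm at most $2^{Ci}$. So the frequencies above $2^{C'i}$ contribute at most $e^{-k}$, if $C'$ is large. There remain $O(k)$ dyadic values of $\Lambda$, and Proposition \ref{prop:high} applies to each of them. This proves \eqref{eq:sandwich}.

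Let $\vf=\Delta_j\vf$ with $\|\vf\|_2=1$. If $K$ is large, then $\|\vf\|_{\mathcal C^1}\le C\lambda^{n/4}$. If $k\le n/4$, then \eqref{eq:flat} and \eqref{eq:sandwich} give
\[
\|\Delta_iQ_s\cL^n\vf\|_2\le Ce^{-ck}+\|(1-Q_u)\cL^{n-2k}\vf\|_2\le Ce^{-ck}+C\lambda^{-k}.
\]
If $k>n/4$, then \eqref{eq:holder} gives the bound $2^{-\theta i}e^{Cn}\le 2^{-\theta i/2}$, for $\eta$ small.
\end{proof}

On functions of zero mean, define $\|\vf\|_\sigma=\sum_i2^{\sigma i}\|\Delta_i\vf\|_2$. We may assume $\sigma<1$, so that $\|\vf\|_\sigma\le C\|\vf\|_{\mathcal C^1}$. For each $j$ there is $n_j\ge1$, with $n_j\le C(j+1)$, such that
\begin{equation}\label{eq:contract}
\|Q_s\cL^{n_j}\Delta_j\vf\|_\sigma\le\tfrac14\,2^{\sigma j/2}\|\Delta_j\vf\|_2 .
\end{equation}
For large $j$ this follows from Lemma \ref{lem:smoothing}. For each of the finitely many other $j$, mixing gives $\|\Delta_iQ_s\cL^n\Delta_j\|\to0$ as $n\to\infty$, for every $i$. Lemma \ref{lem:smoothing} and dominated convergence then give \eqref{eq:contract}.

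Choose $\tau>0$ with $e^{\tau}\le\lambda^{1/2}$ and $e^{\tau n_j}\le2\cdot2^{\sigma j/2}$ for all $j$. Let $\psi$ satisfy
\begin{equation}\label{eq:test}
\|\psi\|_2\le1,\qquad\|(1-Q_s)(\psi\circ f^n)\|_2\le C\lambda^{-n/2}\quad(n\ge0).
\end{equation}
By \eqref{eq:flat}, this holds if $\|\psi\|_{\mathcal C^1}\le1$. Put $\Gamma_n=e^{\tau n}\sup_{\|\vf\|_\sigma\le1}|\mathrm{Cor}_n(\vf,\psi)|$. To bound $\Gamma_n$, it suffices to consider $\vf=\Delta_j\vf$ with $\|\vf\|_2=2^{-\sigma j}$. If $n<n_j$, then $e^{\tau n}|\mathrm{Cor}_n(\vf,\psi)|\le2$. If $n\ge n_j$, then
\[
\mathrm{Cor}_n(\vf,\psi)=\mathrm{Cor}_{n-n_j}(Q_s\cL^{n_j}\vf,\psi)+O\big(2^{-\sigma j}\lambda^{-(n-n_j)/2}\big).
\]
By \eqref{eq:contract}, $\Gamma_n\le C+\frac12\max_{n'<n}\Gamma_{n'}$. Hence $\Gamma_n$ is bounded, and the theorem is proved. \qed

\section{Maps with a central coordinate}\label{sec:int}
A \emph{central coordinate} for $f$ is a $\mathcal C^1$ submersion $\Theta:\bR^d\to E^c$ that is constant on stable and unstable leaves and satisfies $\Theta(x+e)=\Theta(x)+e^c$ for $e\in\bZ^d$. For example, if $F-A$ takes values in $E^u\oplus E^s$, one can take $\Theta(x)=x^c$. Such maps are not accessible, and the mechanism of section \ref{sec:acc} is absent.

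\begin{thm}\label{thm:int}
If $f$ has a central coordinate, then
\[
|\mathrm{Cor}_n(\vf,\psi)|\le Ce^{-cn^{1/4}}\|\vf\|_{\mathcal C^1}\|\psi\|_{\mathcal C^1}.
\]
\end{thm}

\subsection{Linear coordinates}
The arithmetic of $A$ enters through the following fact.

\begin{lem}\label{lem:dense}
The ball of radius $X$ in $E^u\oplus E^s$ is $CX^{-1/(2d)}$-dense in $\bT^d$.
\end{lem}
\begin{proof}
By \cite[Lemma 3]{Katz}, a covector $\xi\in2\pi\bZ^d\setminus\{0\}$ has norm at least $c|\xi|^{-d}$ on $E^u\oplus E^s$. Let $g\ge0$ be a bump function of radius $r$ and integral $1$, centred anywhere. Its smooth average over the ball equals $1+O(X^{-1}\sum|\hat g(\xi)||\xi|^d)=1+O(X^{-1}r^{-2d})$. This is positive when $X\ge Cr^{-2d}$.
\end{proof}

On each centre leaf, $\Theta$ is a proper local diffeomorphism to $E^c$, and hence a diffeomorphism. So $\Phi=\pi+\Theta$ is a homeomorphism of $\bR^d$ that commutes with integer translations. It conjugates $U_a$ and $S_b$ to the translations by $a$ and $b$. Both $\Phi$ and $\Phi^{-1}$ are H\"older.

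The function $\Theta F-B\Theta$ is continuous, periodic, and invariant under $U$ and $S$. It is therefore constant, by Lemma \ref{lem:dense}. Adding a constant to $\Theta$, we may assume that $\Phi F=A\Phi$. Since $D\Theta$ conjugates $Df|_{E^c_f}$ to $B$, we have $M_n\le C$. The measure $\Phi_*m$ need not be Lebesgue measure, so the theorem does not follow from the linear case.

We use $(a,b,z)=(\pi^ux,\pi^sx,\Theta x)$ as coordinates. Fix a large $\rho_0$ and let $D=\{|a|,|b|\le\rho_0\}$. By the coarea formula, $m=\int\mu_z\,dz$, where $\mu_z$ is comparable to the volume on $\{\Theta=z\}$. In particular, each ball of fixed radius in the variables $(a,b)$ has $\mu_z$ measure $\asymp1$.

\begin{lem}\label{lem:poincare}
Let $g,g'$ be bounded periodic functions. Suppose that, within $D\times E^c$, $g$ oscillates by at most $\tau$ on each unstable leaf, and $g'$ oscillates by at most $\tau$ on each stable leaf. Let $\Psi(z)$ be the $\mu_z$-average of $g$ over $D$. Then, for all $z_0$,
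\[
\|g-\Psi\circ\Theta\|_{L^2(D\times\{|z-z_0|\le\rho_0\})}\le C(\|g-g'\|_2+\tau).
\]
\end{lem}
\begin{proof}
The map $S_b$ is the stable holonomy between leaves of $W^{cu}$. For bounded $b$, its Jacobian is bounded above and below. It preserves $\Theta$, whose level sets in these leaves are the unstable leaves. So $S_b$ distorts the volume of unstable leaves by a bounded factor. This holds for almost every $z$ by the coarea formula, and then for every $z$ by continuity.

By (G4), the conditional laws of $a$ given $b$ under $\mu_z|_D$ are therefore comparable to one another. Thus $\mu_z|_D$ is comparable to a product measure, uniformly for almost every $z$. Up to an error $\tau$, $g$ depends only on $b$ and $g'$ only on $a$. For a product measure these two variables are independent. So the variance of $g$ is at most $C(\int_D|g-g'|^2d\mu_z+\tau^2)$. Integrating in $z$ gives the lemma.
\end{proof}

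\subsection{An energy estimate}
The next proposition says that a function of moderate frequency cannot be almost constant along very long stable leaves.

\begin{prop}\label{prop:energy}
If $\int h\,dm=0$ and $N$ is large, then
\[
\|h\|_2\le CN\|(1-Q_s)\cL^Nh\|_2+Ce^{-cN}\|h\|_{\mathcal C^\theta}.
\]
\end{prop}
\begin{proof}
Assume $\|h\|_{\mathcal C^\theta}=1$. Let $\kappa\in(0,\frac18)$ be a small constant, and consider the times $\kappa N\le j\le(1-\kappa)N$. Put
\[
g_j=\cL^jh,\qquad g_j'=\cL^{j-N}Q_s\cL^Nh,\qquad \eta=\|(1-Q_s)\cL^Nh\|_2+\lambda^{-\theta\kappa N}.
\]
Lemma \ref{lem:poincare} applies to $g_j,g_j'$ with $\tau=C\lambda^{-\theta\kappa N}$. It gives functions $\Psi_j$ on $E^c$ such that
\begin{equation}\label{eq:Psi}
\|g_j-\Psi_j\circ\Theta\|_{L^2(D\times\{|z-z_0|\le\rho_0\})}\le C\eta\qquad\text{for all }z_0.
\end{equation}
For $t\in E^c$ define
\[
d_j(t)=\sup_{z_0}\|\Psi_j(\cdot+t)-\Psi_j\|_{L^2(|z-z_0|\le\rho_0)}.
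\]
This is an even and subadditive function of $t$.

We have $g_{j+1}\circ F=g_j$, and $g_j$ is periodic. Both $F$ and the integer translations preserve $m$. The image of $D$ under $A$, or under translation by $e^u+e^s$ with $e$ a basis vector of $\bZ^d$, overlaps $D$ in a set containing a ball of fixed radius. Applying \eqref{eq:Psi} on these overlaps, we obtain
\begin{equation}\label{eq:steps}
|d_{j+1}(Bt)-d_j(t)|\le C\eta,\qquad d_j(e^c)\le C|e|\,\eta\quad(e\in\bZ^d).
\end{equation}

Let $j_1=\lfloor N/2\rfloor$ and $\ell=\lfloor N/4\rfloor$. We claim that
\begin{equation}\label{eq:lattice}
d_{j_1}(e^c)\le CN\eta\qquad\text{if } e\in\bZ^d,\quad |e^u|,|e^s|\le C\lambda^{\ell},\quad |e^c|\le C.
\end{equation}
For $0\le i\le\ell$, let $e_i$ be a lattice point nearest to $A^{-i}e^u$. Then $e_\ell$ and all the vectors $e_i-Ae_{i+1}$ are bounded. By \eqref{eq:steps},
\[
d_{j_1-i}(e_i^c)\le d_{j_1-i-1}(e_{i+1}^c)+C\eta ,
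\]
and so $d_{j_1}(e_0^c)\le CN\eta$. Iterating forwards instead, the same bound holds for a lattice point $e_0'$ nearest to $e^s$. The vector $e-e_0-e_0'$ is bounded, and \eqref{eq:lattice} follows.

Next we treat small translations. The map $x\mapsto x^u+x^s+\Theta x$ is a local $\mathcal C^1$ diffeomorphism commuting with integer translations, and hence a diffeomorphism. If $\rho_0$ is large, the region $|x^u+x^s|\le1$ lies in $D\times E^c$. For $j_0=\lceil\kappa N\rceil$ we have $\|g_{j_0}\|_{\mathcal C^\theta}\le Ce^{C\kappa N}$. Translate $\Theta$ by $t$ while keeping $x^u+x^s$ fixed. Then \eqref{eq:Psi} gives $d_{j_0}(t)\le C\eta+Ce^{C\kappa N}|t|^\theta$. Since $B$ is an isometry, \eqref{eq:steps} yields
\begin{equation}\label{eq:small}
d_{j_1}(t)\le CN\eta+Ce^{C\kappa N}|t|^\theta .
\end{equation}

By Lemma \ref{lem:dense}, each $t$ with $|t|\le2\rho_0$ is within $C\lambda^{-\ell/(2d)}$ of $e^c$ for some $e$ as in \eqref{eq:lattice}. For $\kappa$ small, \eqref{eq:lattice} and \eqref{eq:small} give $d_{j_1}(t)\le CN\eta+Ce^{-cN}$ for all such $t$. Hence $\Psi_{j_1}$ is within this distance of a constant in $L^2(|z|\le\rho_0)$. The set $D\times\{|z|\le\rho_0\}$ covers the torus, so by \eqref{eq:Psi} the same is true of $g_{j_1}$ in $L^2(m)$. Finally, $g_{j_1}$ has zero mean and the same $L^2$ norm as $h$.
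\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm:int}}]
Let $\int\vf\,dm=0$ and $\|\vf\|_{\mathcal C^1}=1$. Put $N=\lceil n^{1/4}\rceil$ and $h_k=Q_s\cL^{kN}\vf$ for $kN\le n$. Lemma \ref{lem:Q} gives $\|h_k\|_{\mathcal C^\theta}\le Cn$ and $\|h_{k+1}-Q_s\cL^Nh_k\|_\infty\le C\lambda^{-\theta N}$. Since $0\le Q_s\le1$, we have $\|Q_sg\|_2^2\le\|g\|_2^2-\|(1-Q_s)g\|_2^2$. Proposition \ref{prop:energy} then implies
\[
\|h_{k+1}\|_2^2\le(1-cN^{-2})\|h_k\|_2^2+Cn^2e^{-cN}.
\]
For $k=\lfloor n/(2N)\rfloor$ we obtain $\|h_k\|_2^2\le Ce^{-cn/N^3}+Cn^3e^{-cN}\le Ce^{-cn^{1/4}}$. If $\psi$ satisfies \eqref{eq:test}, then $|\mathrm{Cor}_n(\vf,\psi)|\le\|h_k\|_2+C\lambda^{-n/4}$.
\end{proof}

\section{Two dimensional centre}\label{sec:two}
From now on, $A$ satisfies the hypotheses of Theorem \ref{thm:main}. Its central eigenvalues are a conjugate pair, and they are not roots of unity. In particular, the characteristic polynomial is not a polynomial in $t^p$ for any $p>1$. So $A$ is pseudo-Anosov in the sense of \cite{RH}, and the following alternative applies.

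\begin{thm}[{Rodriguez Hertz \cite[Sections 5 and 6]{RH}}]\label{thm:RH}
Let $f$ be volume preserving and sufficiently $\mathcal C^{22}$ close to $A$. Then either $f$ is accessible, or $E^u_f\oplus E^s_f$ is integrable. In the second case, the action of $\bZ^d$ on the space of integral leaves in $\bR^d$, identified with a centre leaf, is $\mathcal C^1$ conjugate to the action $z\mapsto z+e^c$ on $E^c$.
\end{thm}

In the second case, let $\Theta$ be the projection to the space of leaves followed by the conjugacy. It is constant along $W^u$ and $W^s$. By (G2), it has a continuous invertible derivative along $W^c$. Hence $\Theta$ is $\mathcal C^1$, and it is a central coordinate.

\subsection{Accessible perturbations}
We now verify the hypothesis of Theorem \ref{thm:acc}. The passage from invariant measures to a conformal structure, and then to a translation structure, follows the strategy of Avila and Viana \cite{AV} for symplectic maps.

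\begin{prop}\label{prop:rigid}
If $f$ is accessible, then there is no continuous family $(\mu_x)$ invariant under $\hat f$ and under the holonomies.
\end{prop}
\begin{proof}
Suppose that such a family exists, and project each $\mu_x$ to the projective line. The map $f$ has a fixed point $p$ near $0$, and $Df|_{E^c_f(p)}$ is close to an irrational rotation. Its projective action therefore has no orbit of period $1$ or $2$. So every atom of $\mu_p$ has mass less than $1/2$. By accessibility, the same holds for every $\mu_x$. On such measures the conformal barycentre \cite{DE} is defined, continuous, and equivariant under linear maps. It gives a continuous conformal structure on $E^c_f$, invariant under all the maps $U_a$ and $S_b$.

Let $W_0=\pi^{-1}(0)$. The measurable Riemann mapping theorem gives a quasiconformal homeomorphism $\zeta:W_0\to\bC$ that is conformal for this structure. Let $g$ be a composition of maps $U_a$, $S_b$ and integer translations, with $gW_0=W_0$. Then $g$ moves points a bounded distance, so it preserves the orientation of $W_0$. Being conformal, it satisfies $\zeta\circ g=\kappa\zeta+\beta$ for some $\kappa,\beta\in\bC$. Since $\zeta$ is quasisymmetric, $|\zeta(gx)-\zeta(x)|=o(|\zeta(x)|)$ as $x\to\infty$. Hence $\kappa=1$.

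For $x,y$ on one centre leaf, put $\delta(x,y)=\zeta(gy)-\zeta(gx)$, where $g$ is any such composition taking that leaf to $W_0$. By the above, this does not depend on $g$. The function $\delta$ is continuous and additive. It is invariant under $U$, $S$ and $\bZ^d$. By compactness and additivity, $|\delta(x,y)|\le C(1+|x-y|)$. Now define
\[
\Omega(x;a,b)=\delta(x,\,S_{-b}U_{-a}S_bU_ax).
\]
The commutator acts on each centre leaf as a translation. So $\Omega$ is a continuous function of $\pi x$, invariant under the projection of $\bZ^d$ to $E^u\oplus E^s$. This projection is dense, because by irreducibility no nonzero integer covector vanishes on $E^c$. Thus $\Omega$ does not depend on $x$.

The translation by $\Omega(a,b)$ along centre leaves commutes with $U$ and $S$. So $\Omega$ is additive in each variable and, being continuous, bilinear. But $|\Omega(a,b)|\le C(1+|a|+|b|)$, and therefore $\Omega=0$. This means that $U$ and $S$ commute. The set of points accessible from a given point of the torus then meets each centre leaf in a countable set. This contradicts accessibility.
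\end{proof}

\subsection{Symplectic perturbations}
On $\bT^4$, the volume preserving conjugacy in the next lemma was obtained in \cite{AV}.

\begin{lem}\label{lem:sympl}
If $f$ has a central coordinate and preserves a constant symplectic form, then $\Phi_*m=m$.
\end{lem}
\begin{proof}
By (G1), $E^c_f$ is the symplectic orthogonal of $E^u_f\oplus E^s_f=\ker D\Theta$. So the Hamiltonian vector fields $X_1,X_2$ of the two components of $\Theta$ are continuous, periodic, and span $E^c_f$. Since $\det B=1$, the Poisson bracket $\{\Theta_1,\Theta_2\}$ is invariant under $f$. By Theorem \ref{thm:int} it is constant, and the constant is not zero.

A curve tangent to $E^c_f$ has bounded length under iteration, so $\pi$ is constant on it. Along an integral curve of $X_i$, therefore, $\pi$ is constant and $\Theta$ moves with constant velocity. Thus $X_1,X_2$ are uniquely integrable, and $\Phi$ conjugates their flows to translations spanning $E^c$.

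The fields $X_i$ are uniform limits of smooth divergence free fields. By unique integrability, their flows are limits of volume preserving flows, and so they preserve $m$. Hence $\Phi_*m$ is invariant under $E^c$. This subgroup is dense in $\bT^d$, so $\Phi_*m=m$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[{\bfseries Proof of Theorem \ref{thm:main}}]
By mollification, it suffices to treat $\mathcal C^1$ observables. If $f$ is accessible, then Proposition \ref{prop:rigid} and Theorem \ref{thm:acc} give $\gamma=1$. By Theorem \ref{thm:RH}, this includes case (i). Otherwise $f$ has a central coordinate, and Theorem \ref{thm:int} gives $\gamma=1/4$. If in addition $f$ is symplectic, then by Lemma \ref{lem:sympl} it is conjugate to $A$ by a volume preserving bi-H\"older homeomorphism. The automorphism $A$ mixes H\"older observables exponentially \cite{Lind}, and hence so does $f$.
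\end{proof}

\begin{proof}[{\bfseries Proof of Corollary \ref{cor:clt}}]
Partition $[0,1)^d$ into its intersections with stable leaves. Let $\mathcal A_0$ be the corresponding $\sigma$-algebra and $\mathcal A=\bigvee_{j\ge0}f^{-j}\mathcal A_0$. Let $\psi$ be $\mathcal A$-measurable with $|\psi|\le1$. Then $\psi\circ f^n$ is constant on the support of $Q_s(x,\cdot)$, unless $f^jx$ is within $C\lambda^{-j}$ of a face of the cube for some $j\ge n$. The exceptional set has measure at most $C\lambda^{-n}$. So $\psi$ satisfies \eqref{eq:test}, which is all that the proofs of Theorems \ref{thm:acc} and \ref{thm:int} require of $\psi$.

For H\"older $\vf$ of zero mean, it follows that $\mathbb E(\vf\,|\,f^{-n}\mathcal A)$ is $O(e^{-cn^{1/4}})$ in $L^1$. Being uniformly bounded, it decays in the same way in $L^2$. Also, $\vf-\mathbb E(\vf\,|\,f^n\mathcal A)$ is exponentially small. Both sequences are thus summable in $L^2$, which is the hypothesis of Gordin's central limit theorem \cite{Gordin}.
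\end{proof}

\subsection{Conclusion and comparisons}\label{sec:concl}
For smooth perturbations, Theorem \ref{thm:main} turns the stable ergodicity of \cite{RH} into stable mixing with a rate. In the symplectic setting of \cite{AV} it gives stable exponential mixing. Whenever $\gamma=1$, the series $\sum_nz^n\mathrm{Cor}_n(\vf,\psi)$ is holomorphic in a disc of radius larger than one, so an annulus inside the unit circle is free of resonances. The constants $C,c$ depend on $f$, and we do not claim that they are uniform in $\cU$.

That the dynamics of covectors can produce a spectral gap is known for endomorphisms \cite{Ts} and for random diffeomorphisms \cite{DD}. In those works the hypothesis is an expansion on average. Theorem \ref{thm:acc} uses both time directions at once, and so it needs no information on the signs of the exponents. Splitting a frequency cutoff according to orbit segments of logarithmic length is a familiar device in semiclassical analysis, see for example \cite{DJ}.

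Two questions remain open here. The first is whether the rate in Theorem \ref{thm:int} can be made exponential. Our argument extracts one loss of energy in every $N$ steps. Heuristically, an exponential rate would require the orbit of a central covector of size $e^{cN}$ to stay away from the dual lattice for a fixed fraction of $N$ consecutive times. This resembles the open problems on the digits of algebraic numbers, and we cannot prove it. The second question concerns a centre of higher dimension. Theorems \ref{thm:acc} and \ref{thm:int} still apply there, but we do not have a classification of the perturbations that would reduce the problem to them.

\appendix
\section{Proof of Lemma \ref{lem:local}}\label{app}
Let $K(y,x)=(2\pi)^{-d}\int b_l(y,\xi)e^{i\xi\cdot x}d\xi$ and $\chi^y=K(y,\cdot)*h$. Then $\Op(b_l)h(y)=\chi^y(y)$. For fixed $y$, the function $\chi^y$ is a trigonometric polynomial whose frequencies satisfy $b_l(y,\xi)\ne0$. Integration by parts gives
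\[
|K|+|\nabla_yK|+\Lambda^{-1}|\nabla_xK|\le e^{Ck}\Lambda^d(1+\Lambda|x|)^{-d-1}.
\]
Put $y_0=Y(0)$ and $M=\cM h(y_0)$. For all $x$ and $y$, it follows that
\begin{equation}\label{eq:frozen}
|\chi^y(x)|+|\nabla_y\chi^y(x)|+\Lambda^{-1}|\nabla_x\chi^y(x)|\le e^{Ck}(1+\Lambda|x-y_0|)^{d+1}M .
\end{equation}

For $|t|\le T$ we have
\[
|Y(t)-y_0|\le e^{Ck}T,\qquad|Y(t)-y_0-Lt|\le e^{Ck}T^2,\qquad|\tilde q(t)-\tilde q(0)|\le CT^\theta .
\]
In this range, the right hand side of \eqref{eq:frozen} is at most $Z^{2d+3}M$. Therefore
\[
\begin{split}
\big|\tilde q(t)\chi^{Y(t)}(Y(t))-\tilde q(0)\chi^{y_0}(y_0+Lt)\big|&\le e^{Ck}(T+\Lambda T^2+T^\theta)Z^{2d+3}M\\
&\le\Lambda^{-\theta}Z^{2d+6}M=Z^{-2}M.
\end{split}
\]

By a smooth cutoff in frequency, write $G=G_0+G_1$, where $\hat G_0$ is supported in the ball of radius $Z^{1/2}$. Then $|G_1(s)|\le C_pZ^{-p}(1+|s|)^{-p}$ for every $p$. Set
\[
v(t)=G_0(t/T)\,\tilde q(0)\,\chi^{y_0}(y_0+Lt).
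\]
Since $Z^{1/2}/T=\Lambda Z^{-1/2}$, the Fourier transform of $v$ has the required support.

The error $e$ is the sum of two terms. The first is supported in $|t|\le T$ and is bounded by $CZ^{-2}M$. The second is $G_1(t/T)\tilde q(0)\chi^{y_0}(y_0+Lt)$. By \eqref{eq:frozen}, it is at most $C_pZ^{2d+3-p}(1+|t|/T)^{d+1-p}M$. Taking $p=2d+5$ concludes the proof. \qed

\end{document}
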